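# AN ABSTRACT CHARACTERIZATION OF APPROXIMATELY FINITE C\*-ALGEBRAS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a separable C\*-algebra is AF if and only if it is nuclear, it has real rank zero and stable rank one, its $K_0$-group is unperforated, its $K_1$-group vanishes, and its ideals satisfy the universal coefficient theorem. No simplicity, $\mathcal Z$-stability or bound on the nuclear dimension is assumed. The result is applied to crossed products by partial automorphisms.

## 1. Introduction

It is often easy to show that a C\*-algebra is not approximately finite dimensional (AF). An AF-algebra is nuclear, has real rank zero and stable rank one, and has unperforated $K_0$ and trivial $K_1$, so it is enough that one of these properties fails. To show that an algebra is AF, one usually has to find its finite dimensional subalgebras, as Putnam [29] did for certain subalgebras of crossed products of the Cantor set. Effros [11] asked for an abstract characterization of AF-algebras, which would do for them what Connes' theorem [7] does for hyperfinite von Neumann algebras.

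A concrete form of this problem appears in the work of Exel. He proved in [16] that every AF-algebra is the crossed product of a commutative AF-algebra by a partial automorphism, and he asked which crossed products by partial automorphisms are AF. By his own theorem, an answer has to accommodate every AF-algebra, whatever its ideals may be.

For simple algebras, Effros' problem is settled by the classification program (see [23], [32], [6]), together with the recent proof that strict comparison implies absorption of the Jiang–Su algebra $\mathcal Z$ ([25], [26]; see also [14]). Brown's extension theorem [4] then covers algebras with a composition series whose factors are simple or commutative. A general AF-algebra need not have such a series, nor a faithful trace, and it fails to absorb $\mathcal Z$ as soon as it has an elementary subquotient. Arbitrary ideal lattices are allowed in Kirchberg's classification theorem [18] and in the classification by trace cones in [27]. Both, however, first take a tensor product which destroys the AF property.

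Our main result, Theorem (5.4), solves the problem in general. The necessary conditions listed above are sufficient, provided the ideals satisfy the universal coefficient theorem (UCT). This last condition is also necessary, and no separable nuclear algebra is known to violate it. In Exel's setting it follows from the others, and Theorem (6.1) answers his question for commutative and AF coefficient algebras, among others.

In section (2) we obtain finite dimensional approximations uniformly in trace. For simple algebras, the underlying passage from real rank zero to approximately central projections is due to [26]. We give a complete proof, since we must allow finite dimensional representations. Section (3) constructs an AF-subalgebra which is dense in trace in all corners at once, and section (4) shows that the resulting errors can be absorbed. The main theorem is proved in section (5) and applied in section (6).

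The plan of sections (3) to (5) follows Schafhauser's trace-kernel method [30], [31], with a hereditary subalgebra in place of the trace-kernel ideal, as in [2]. Lemma (4.1) is a form of property (SI) of Matui and Sato [24], and Lemma (5.2) is a stable uniqueness statement in the spirit of [9]. We use Kirchberg's theorem, but none of the results on simple stably finite algebras quoted above.

As for notation, homomorphisms preserve adjoints, ideals are closed and two-sided, and finite dimensional subalgebras of a unital algebra are understood to contain its unit. We write $\mathcal K$ for the compact operators, $T(A)$ for the tracial states, $\|x\|_\tau=\tau(x^*x)^{1/2}$ and $\|x\|_2=\sup_{\tau\in T(A)}\|x\|_\tau$. We fix a free ultrafilter $\omega$ and regard $A$ as a subalgebra of its norm ultrapower $A_\omega$.

The *diagonal argument* is Lemma A.1 of [21]. It concerns countably many unknown sequences with prescribed norm bounds, and countably many conditions, each asking that a non-negative function of the $n$-th terms tend to zero along $\omega$. If any finitely many of the conditions can be met up to an arbitrarily small error, then all of them can be met exactly.

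## 2. Approximation in Trace

**2.1. Definition.** *A unital separable C\*-algebra is admissible if it is nuclear, has real rank zero and stable rank one, and has unperforated $K_0$-group.*

Corners of admissible algebras are admissible, and stable rank one gives cancellation of projections. Real rank zero passes to hereditary subalgebras, quotients and products, and it allows projections to be lifted from quotients [5]. We shall use three further standard facts.

**(P)** *Given a finite subset $Y$ of a unital algebra of real rank zero and $\delta>0$, there are projections $f_\alpha$ with sum $1$ such that each $f_\alpha yf_\alpha$, $y\in Y$, is within $\delta$ of a scalar multiple of $f_\alpha$.*

Indeed, we may take the elements of $Y$ to be self-adjoint. Approximate the first by an element of finite spectrum, compress the second to each of the resulting spectral projections, and continue.

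**(L)** *Let $\rho\colon R\to Q$ be a surjective homomorphism, where $R$ is unital of real rank zero. If $D_0\subseteq R$ and $\bar D\subseteq Q$ are finite dimensional and $\rho(D_0)\subseteq\bar D$, then $\bar D=\rho(D)$ for some finite dimensional $D\supseteq D_0$.*

Cutting down by one minimal projection from each summand of $D_0$, we may assume that $D_0$ is commutative. Choose matrix units for $\bar D$ whose diagonal contains $\rho(D_0)$. Lift the diagonal units to orthogonal projections $f_i$, each lying under a minimal projection of $D_0$. In each summand lift the first column to elements $w_i\in f_iRf_1$, with $w_1=f_1$. For a large enough projection $g\in f_1(\ker\rho)f_1$, the polar parts of the $w_i(f_1-g)$ are partial isometries in $R$ with initial projection $f_1-g$. Together with $D_0$ they generate $D$.

**(K)** *Every finite dimensional subalgebra of an admissible algebra $A$ is the first term of an increasing sequence of such subalgebras, whose closed union $B$ is such that $K_0(B)\to K_0(A)$ is an order isomorphism.*

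This holds because $K_0(A)$ is a dimension group ([33], [12]), so that Elliott's argument [13] applies by cancellation. Ideals of $A$ and of $B$ correspond to order ideals of $K_0$. Hence $I\mapsto B\cap I$ is a bijection of the ideal lattices, and corresponding ideals and quotients have the same ordered $K_0$-groups.

For the rest of this section we fix an admissible algebra $A$ and a finite dimensional subalgebra $D_0$.

**2.2. Lemma.** *Given a finite set $Y\subseteq A$ and $\delta>0$, there are finite dimensional subalgebras $D_1,\dots,D_m$ containing $D_0$, and elements $d_k(y)\in D_k$, such that*
$$\frac1m\sum_{k=1}^m\sum_{y\in Y}\|y-d_k(y)\|_\tau^2<\delta\qquad\text{for all }\tau\in T(A).$$

**Proof.** Fix $\tau$. The algebra $\pi_\tau(A)''$ is hyperfinite [7], so $\pi_\tau(Y)$ can be approximated in $\|\cdot\|_\tau$ from a finite dimensional subalgebra containing $\pi_\tau(D_0)$. By Kaplansky's theorem, $\ell^\infty(A)$ maps onto the tracial ultrapower of $\pi_\tau(A)''$. Applying (L) and choosing a coordinate, we obtain the inequality for this $\tau$ with $m=1$. The minimax theorem on $T(A)$ now gives a convex combination which works for all $\tau$. Its coefficients may be taken rational, and then equal, by repeating terms. $\square$

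To combine the $D_k$ into one algebra we need to divide projections, which is not possible in representations of small dimension. We therefore remove these first.

Call a projection $q$ a *$(Y,\delta)$-cut* if it commutes with $D_0$ and there is a finite dimensional subalgebra $D$ of $(1-q)A(1-q)$, containing $(1-q)D_0$, such that
$$\operatorname{dist}(y,\,D+qAq)<\delta\qquad\text{for }y\in Y.$$
We allow $q=0$. Cuts get *finer* as $Y$ increases and $\delta$ decreases. Note that a sufficiently fine cut of $qAq$, relative to $qD_0$, is again a $(Y,\delta)$-cut of $A$.

**2.3. Lemma.** *Given $Y$, $\delta$ and an integer $N$, there is a $(Y,\delta)$-cut $q$ such that every projection in $qAq$ is an orthogonal sum of projections $f^++f^-+f^0$ with $f^+\sim f^-$ and $N[f^0]\le[q]$.*

**Proof.** Take $B=\overline{\bigcup B_n}$ as in (K). Let $I$ be the ideal of $A$ generated by all summands of size at least $N$ of all the $B_n$. In $K_0(A/I)=K_0(B/(B\cap I))$ there is no non-zero positive $x$ with $Nx\le[1]$. An irreducible representation of $A/I$ of dimension at least $N$ would produce such an $x$, by Glimm's lemma and real rank zero. Hence $A/I$ is subhomogeneous. Its homogeneous subquotients have real rank zero and so are AF. Thus $A/I$ is AF by [4].

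By (L) there is a finite dimensional $D_1\supseteq D_0$ such that each $y\in Y$ is at distance less than $\delta$ from some $d_y+j_y$, with $d_y\in D_1$ and $j_y\in I$. We may assume that all $j_y$ lie in $q_0Aq_0$ for a projection $q_0\in I$. For large $n$, the class $[q_0]$ is represented in summands of $B_n$ of size at least $N$. Let $r$ be its central support in $B_n$. Then $r$ and $q_0$ generate the same ideal.

This ideal has an approximate unit of projections commuting with $D_1$. Choose $q$ among them with $qq_0\approx q_0$ and $qr\approx r$. Then $q$ is a $(Y,\delta)$-cut, with $D=(1-q)D_1$, and $[r]\le[q]\le K[r]$ for some $K$.

Let $f\le q$. For large $l$, these inequalities and $0\le[f]\le[q]$ hold for representatives in $K_0(B_l)$. In each summand of $B_l$ the rank of $r$ is zero or at least $N$, so the same is true of $[q]$. Write $[f]=2x+x_0$, where $x\ge0$ and $x_0$ has ranks $0$ or $1$. Then $Nx_0\le[q]$, and cancellation gives the decomposition of $f$. $\square$

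A *reducing sequence* is a sequence $(q_n)$ of cuts whose terms are eventually $(Y,\delta)$-cuts, for every $Y$ and $\delta$. Such a sequence is asymptotically central, so
$$\theta(a)=(q_naq_n)_n$$
is a unital homomorphism from $A$ to the norm ultraproduct $M=\prod_\omega q_nAq_n$. A *limit trace* on $M$ is one of the form $\lim_\omega\tau_n$ with $\tau_n\in T(q_nAq_n)$. Its composition with $\theta$ belongs to $T(A)$.

Arguing by contradiction, we deduce the following. On a given compact subset of $A$, compression by a sufficiently fine cut $q$ is as nearly multiplicative as we wish. On that set, moreover, each functional $\tau(q\,\cdot\,q)$ with $\tau\in T(qAq)$ is as close as we wish to a member of $T(A)$.

**2.4. Lemma.** *Given a finite set $Y\subseteq A$ and $\delta>0$, there are arbitrarily fine cuts $q$ for which some self-adjoint $x\in qAq$ satisfies*
$$\|[x,y]\|_\tau<\delta,\qquad|\tau(xy)|<\delta,\qquad|\tau(x^2y)-\tau(y)|<\delta,\qquad\tau(x^4)<4$$
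*for all $y\in qYq$ and $\tau\in T(qAq)$.*

**Proof.** By (2.3), choose a reducing sequence such that every projection of $M$ has the form $f^++f^-+f^0$, where $f^+\sim f^-$ and all limit traces vanish on $f^0$. It is enough to find $x\in M$ satisfying the inequalities, with a uniform margin, for $y\in\theta(Y)$ and all limit traces.

We claim that, given a finite dimensional $D\subseteq M$ and a finite set $W\subseteq M$, there is a self-adjoint unitary $s\in M\cap D'$ with $\tau(sw)$ arbitrarily small, uniformly in $w\in W$ and in the limit trace $\tau$. Averaging over the unitaries of $D$, we may assume that $W\subseteq M\cap D'$. This algebra is isomorphic to a direct sum of corners of $M$, so we may apply (P) in it and split each of the resulting projections. Then $s=\sum_\alpha(f_\alpha^+-f_\alpha^-+f_\alpha^0)$ will do, since $\tau(sw)=\sum_\alpha\tau(sf_\alpha wf_\alpha)$ and $\tau(sf_\alpha)=0$.

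Take $D_1,\dots,D_m$ from (2.2), with $\delta^2/8$ in place of $\delta$, and suppress $\theta$ from the notation. Put $z_0=0$ and $z_k=z_{k-1}+m^{-1/2}s_k$, where the $s_k\in M\cap D_k'$ are chosen successively by the claim. Expand the traces below using $s_k^2=1$. Every term containing a single $s_k$ has the form $\tau(s_kw)$, with $w$ determined before $s_k$ is chosen. So we can arrange that, up to arbitrarily small errors,
$$\tau(z_ky)=\tau(z_{k-1}y),\qquad\tau(z_k^2y)=\tau(z_{k-1}^2y)+\tfrac1m\tau(y),$$
$$\|[z_k,y]\|_\tau^2=\|[z_{k-1},y]\|_\tau^2+\tfrac1m\|[s_k,y]\|_\tau^2,$$
$$\tau(z_k^4)\le\tau(z_{k-1}^4)+\tfrac6m\tau(z_{k-1}^2)+\tfrac1{m^2}$$
for $y\in Y\cup\{1\}$. The last line uses $\tau(zszs)\le\tau(z^2)$.

Since $\|[s_k,y]\|_\tau\le2\|y-d_k(y)\|_\tau$, summing over $k$ shows that $x=z_m$ satisfies
$$\tau(xy)=0,\qquad\tau(x^2y)=\tau(y),\qquad\|[x,y]\|_\tau^2\le\delta^2/2,\qquad\tau(x^4)\le3,$$
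up to arbitrarily small errors. $\square$

**2.5. Theorem.** *Let $A$ be admissible and let $D_0\subseteq A$ be finite dimensional. Given a finite set $F\subseteq A$ and $\varepsilon>0$, there is a finite dimensional $D\supseteq D_0$ such that every element of $F$ is within $\varepsilon$ of $D$ in $\|\cdot\|_2$.*

**Proof.** We first construct a reducing sequence $(q_n)$ and self-adjoint elements $h_n\in q_nAq_n$ such that, for $a\in A$ and $\xi\in\mathbb R$,
$$\|[h_n,a_n]\|_\tau\to0,\qquad\tau(a_ne^{i\xi h_n})-e^{-\xi^2/2}\tau(a_n)\to0,\tag{1}$$
uniformly in $\tau\in T(q_nAq_n)$. Here $a_n=q_naq_n$. The argument is Lindeberg's proof of the central limit theorem.

Let $Y_n$ be increasing finite sets of contractions, with union dense in the unit ball. Fix $n$ and put $L=n^{1/7}$. For $j=0,\dots,n$ we construct a $(Y_n,1/n)$-cut $q$ and a self-adjoint $h\in qAq$ such that
$$\|[h,y]\|_\tau<\frac1n,\qquad\Bigl|\tau(ye^{i\xi h})-\Bigl(1-\frac{\xi^2}{2n}\Bigr)^j\tau(y)\Bigr|<(j+1)L^3n^{-3/2}\tag{2}$$
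for $y\in qY_nq$, $|\xi|\le L$ and $\tau\in T(qAq)$. For $j=0$ take $q=1$ and $h=0$.

Given $q$ and $h$ for some $j$, apply (2.4) in $qAq$ with a very small tolerance. Use a finite set containing $h$, $qY_nq$ and a fine net in the compact set of all $ye^{i\xi h}$ occurring in (2). We obtain $q'\le q$ and $x$. If $q'$ is fine enough, it is a $(Y_n,1/n)$-cut of $A$, and by the remarks preceding (2.4) the strict inequalities (2) remain true for $q'$ and $h'=q'hq'$.

Put $h''=h'+n^{-1/2}x$. It satisfies the first inequality of (2). For the second, we use the estimates
$$\|e^{i(b+c)}-e^{ib}e^{ic}\|_\tau\le\tfrac12\|[b,c]\|_\tau,\qquad\tau\bigl(|e^{i\eta x}-1-i\eta x+\tfrac12\eta^2x^2|\bigr)\le\tfrac12|\eta|^3.$$
The first holds for all self-adjoint $b,c$, and the second follows from $\tau(x^4)<4$. With $\eta=\xi n^{-1/2}$, they show that for $y\in q'Y_nq'$
$$\Bigl|\tau(ye^{i\xi h''})-\Bigl(1-\frac{\xi^2}{2n}\Bigr)\tau(ye^{i\xi h'})\Bigr|<L^3n^{-3/2}.$$
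This gives (2) for $j+1$. The pairs obtained for $j=n$ satisfy (1). By real rank zero we may also assume that each $h_n$ has finite spectrum.

Now take $D_1,\dots,D_m$ from (2.2) for $F$ and $\varepsilon^2/4$. Divide $\mathbb R$ into $m$ intervals of equal Gaussian measure, and let $p_{1,n},\dots,p_{m,n}$ be the corresponding spectral projections of $h_n$. Let $\bar M$ be the quotient of $M$ by the ideal of elements whose seminorms $\|\cdot\|_\tau$ vanish for all limit traces. Write $p_k$ for the image of $(p_{k,n})_n$, and regard $\theta$ as a map into $\bar M$.

By (1) and Lévy's continuity theorem,
$$\tau(p_k\theta(a))=\tfrac1m\tau(\theta(a))$$
for $a\ge0$ and every limit trace. Since the distribution of $h_n$ tends uniformly to the Gaussian, $p_k$ can be approximated, uniformly in the seminorms $\|\cdot\|_\tau$, by elements $(g(h_n))_n$ with $g$ bounded and Lipschitz. These commute with $\theta(A)$, because $\|[g(h),a]\|_\tau\le\operatorname{Lip}(g)\|[h,a]\|_\tau$. Hence so does $p_k$.

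Thus $\bar D=\sum_kp_k\theta(D_k)$ is a finite dimensional algebra containing $\theta(D_0)$, and for $a\in F$
$$\Bigl\|\theta(a)-\sum_kp_k\theta(d_k(a))\Bigr\|_\tau^2=\frac1m\sum_k\|a-d_k(a)\|_{\tau\circ\theta}^2<\frac{\varepsilon^2}4.$$
Lift $\bar D$ to $\prod_nq_nAq_n$ by (L). For $\omega$-almost all $n$, we get a finite dimensional subalgebra of $q_nAq_n$ which contains $q_nD_0$ and approximates $q_nFq_n$ within $2\varepsilon/3$, uniformly in trace. For large such $n$, its sum with the finite dimensional algebra attached to the cut $q_n$ is the required $D$. $\square$

## 3. An AF-Subalgebra

In this section and the next, $A$ is a non-zero admissible algebra.

**3.1. Proposition.** *There are increasing sequences of finite dimensional subalgebras $B_n\subseteq A$ and of maximal abelian subalgebras $C_n\subseteq B_n$, with closed unions $B$ and $C$, such that:*

(i) *$K_0(B)\to K_0(A)$ is an order isomorphism;*

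(ii) *for every ideal $I$ of $A$, the algebra $B\cap I$ contains an approximate unit for $I$;*

(iii) *for every projection $p\in\bigcup B_n$, the algebra $pBp$ is dense in $pAp$ for the seminorm $\|\cdot\|_2$ of $pAp$;*

(iv) *if $E_n(a)=\sum_ffaf$, where $f$ runs over the minimal projections of $C_n$, then $E_n(a)$ converges in norm to an element $E(a)$ of $C$, for every $a\in A$.*

**Proof.** We describe countably many tasks. Each can be carried out at any stage by enlarging $B_n$ and $C_n$, and remains accomplished afterwards. It then suffices to schedule all of them.

For (i), use (K) to kill the kernel of $K_0(B_n)\to K_0(A)$, and to represent a given positive element of $K_0(A)$ by a positive element.

For (ii), let $p$ belong to a countable dense set of projections of $A$, and let $\varepsilon>0$ be rational. Adjoin a projection $r$ which commutes with $B_n$, lies in the ideal generated by $p$, and satisfies $\|rp-p\|<\varepsilon$. This is enough, since every ideal is the closed span of its projections.

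For (iii), there are only countably many $p$ up to unitary equivalence in $\bigcup B_n$. Given $p\in B_n$ and $a$ in a countable dense subset of $pAp$, apply (2.5) to $pB_np\subseteq pAp$. The resulting algebra generates, together with $B_n$, a finite dimensional algebra.

For (iv), let $a$ belong to a countable dense subset of $A$. Choose matrix units $e^v_{ij}$ for $B_n$ with diagonal $C_n$. Apply (P) in each $e^v_{11}Ae^v_{11}$ to the elements $e^v_{1i}ae^v_{i1}$, and adjoin the resulting projections $f$. Let $C_{n+1}$ be spanned by the $e^v_{i1}fe^v_{1i}$. Then $E_{n+1}(a)$ is within $\varepsilon$ of some $c\in C_{n+1}$, and so is $E_l(a)=E_l(E_{n+1}(a))$ for every $l>n$. $\square$

We fix these algebras from now on. Note that $E$ is a conditional expectation onto $C$ and that $E(I)=C\cap I$ for every ideal $I$ of $A$. In particular $E(I)$ generates $B\cap I$ as an ideal of $B$.

For a non-zero projection $p\in\bigcup B_n$ and $x\in A$, put
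$$\|x\|_p=\sup_{\tau\in T(pAp)}\tau(px^*xp)^{1/2}.$$
Then $\|x\|_p=\|xp\|_p$ and $\|yx\|_p\le\|y\|\,\|x\|_p$. Suppose that $r$ is another such projection, lying in the ideal generated by $p$, say $[r]\le K^2[p]$. Each $\tau\in T(pAp)$ extends to a densely defined trace on that ideal, with $\tau(r)\le K^2$. Therefore
$$\|xry\|_p\le K\|x\|_r\|y\|\qquad\text{for }x,y\in A.\tag{3}$$
In particular, for $p\in B_n$, the seminorm $\|\cdot\|_p$ is dominated by a multiple of the sum of those given by the minimal central projections of $B_n$. So countably many conditions suffice to define
$$\mathcal N=\{(x_n)\in A_\omega:\ \lim_\omega\|x_n\|_p=\lim_\omega\|x_n^*\|_p=0\text{ for all }p\},$$
and membership in $\mathcal N$ may be required in a diagonal argument.

The set $\mathcal N$ is a hereditary subalgebra of $A_\omega$. For $a\in A$, (3.1.ii) shows that $ap$ is a norm limit of elements $rap$, with $r$ as in (3). Hence $\mathcal Na\subseteq\mathcal N$, and $A+\mathcal N$ is a C\*-algebra having $\mathcal N$ as an ideal.

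All states on the $K_0$-group of an admissible algebra come from tracial states ([1], [19]), so non-zero corners of $A$ have tracial states. If $a\ne0$, there is a non-zero projection $p'$ with $p'a^*ap'$ invertible in $p'Ap'$. It is unitarily equivalent to a projection in $\bigcup B_n$, so $\|au\|_p>0$ for some $p$ and some unitary $u\in A$. Thus $A\cap\mathcal N=0$.

For $R=A$ or $R=B$ we put
$$\mathcal E_R=(A+\mathcal N)\cap R_\omega,\qquad\mathcal N_R=\mathcal N\cap R_\omega,$$
and we let $\pi\colon\mathcal E_R\to A$ be the natural homomorphism. Its kernel is $\mathcal N_R$.

**3.2. Lemma.** *The map $\pi\colon\mathcal E_B\to A$ is surjective.*

**Proof.** Let $a\in A$ be self-adjoint, and let $z_1,\dots,z_m$ be the minimal central projections of $B_n$. The element $x=z_iaz_j$ lies in the intersection of the ideals generated by $z_i$ and by $z_j$. By (3.1.ii), it is close in norm to $rxr$ for a projection $r\in\bigcup B_l$ in this intersection. By (3.1.iii), choose $y\in rBr$ with $\|rxr-y\|_r=\|(rxr-y)^*\|_r$ very small. Then (3) shows that $\|x-z_iyz_j\|_{z_j}$ and $\|(x-z_iyz_j)^*\|_{z_i}$ are small.

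Summing over $i,j$ and taking the real part, we obtain a self-adjoint $b_n\in B$ with all $\|a-b_n\|_{z_j}$ as small as we wish. We can therefore arrange that $\|a-b_n\|_p\to0$ for every $p$.

The sequence $(b_n)$ may be unbounded, so we consider $t_n=(b_n+i)^{-1}-(a+i)^{-1}$, which has norm at most $2$. Given $p$, choose $r$ as in (3) such that $y=r(a+i)^{-1}p$ is close to $(a+i)^{-1}p$. Then $t_np$ is close in norm, uniformly in $n$, to
$$t_n(a+i)y=(b_n+i)^{-1}(a-b_n)y,$$
which tends to zero in $\|\cdot\|_p$ by (3). The same argument with $-i$ applies to $t_n^*$. Hence $(t_n)\in\mathcal N$, and the C\*-algebra $\pi(\mathcal E_B)$ contains $(a+i)^{-1}$. It therefore contains $a$. $\square$

**3.3. Lemma.** *Let $R$ be $A$ or $B$.*

(i) *For every separable subalgebra $S\subseteq\mathcal E_R$ there is a positive contraction $k\in\mathcal N_R$ which commutes with $S$ and acts as a unit on $S\cap\mathcal N$.*

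(ii) *For every positive contraction $k\in\mathcal N_R\cap B'$ there is $s\in\mathcal N_R\cap B'$ with $s^*s=k$ and $ks=0$.*

**Proof.** For (i), apply the diagonal argument to an approximate unit of $S\cap\mathcal N$ which is quasicentral in $S$.

For (ii), fix $n$ and $\varepsilon>0$. Represent $k$ by positive contractions $k_m\in R\cap B_n'$ of finite spectrum, and let $g_m$ be the spectral projection of $k_m$ for $[\varepsilon,1]$. Let $e$ be a minimal projection of $B_n$. Since $g_m\le k_m/\varepsilon$, for $\omega$-almost all $m$ we have $\tau(g_me)<1/2$ for every $\tau\in T(eAe)$. Thus $[e]-2[g_me]$ is strictly positive on all states of $K_0(eAe)$, and so is positive by unperforation.

By (3.1.i) and cancellation, $g_me$ is subequivalent to $e-g_me$ in $eRe$. Doing this in each summand of $B_n$, we get $v_m\in R\cap B_n'$ with $v_m^*v_m=g_m$ and $g_mv_m=0$. The contraction $s=(v_mk_m^{1/2})_m$ commutes with $B_n$ and satisfies $\|s^*s-k\|\le\varepsilon$ and $\|ks\|\le\varepsilon$.

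The diagonal argument gives $s\in R_\omega\cap B'$ with $s^*s=k$ and $ks=0$. As $s$ commutes with every $p$, the trace property shows that $s\in\mathcal N$. $\square$

## 4. Absorption

Let $R$ be $A$ or $B$. Throughout this section, $S$ is a separable C\*-algebra with $B\subseteq S\subseteq\mathcal E_R$ and $\pi(S)=A$. We put $J=S\cap\mathcal N$ and fix $k$ as in (3.3.i). A map from $A$ to finite or infinite matrices over $B$ is *ideal preserving* if each of its entries maps every ideal of $A$ into itself.

We need Proposition 4.2 of [22]. Let $\mathcal C$ be a convex cone of completely positive maps from a separable nuclear algebra into a C\*-algebra. Suppose that, along with $\varphi$, it contains all maps $a\mapsto\sum_{\mu,\nu}c_\mu^*\varphi(a_\mu^*aa_\nu)c_\nu$. Then a completely positive map $\eta$ lies in the point-norm closure of $\mathcal C$, provided each $\eta(a)$ lies in the ideal generated by $\{\varphi(a):\varphi\in\mathcal C\}$.

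**4.1. Lemma.** *Let $\eta\colon A\to M_n(B)$ be completely positive and ideal preserving. Then there are $x_1,\dots,x_n\in\mathcal N_R$ such that $kx_i=0$ and*
$$x_i^*yx_j=k^2\eta(\pi(y))_{ij}\qquad\text{for all }y\in S.$$

**Proof.** We first find $s_1,s_2,\dots\in\mathcal N_R\cap B'$ with
$$s_i^*s_i=k^2,\qquad ks_i=0,\qquad s_i^*Ss_j=0\quad(i\ne j).$$
Given $s_1,\dots,s_{i-1}$, apply (3.3.i) to the algebra generated by these elements, $k$ and $S$, to obtain $k'$. Apply (3.3.ii) to $k'$ to obtain $s'$, and put $s_i=s'k$. This works because $k's_i=0$, while $k'$ acts as a unit on $k$ and on $Ss_j$ for $j<i$.

Since $Js_i=Jks_i=0$, the map $y\mapsto s_i^*ys_i$ factors through a contraction on $A$. Let $f_1,\dots,f_l$ be the minimal projections of $C_m$ and put $t=\sum_\alpha s_\alpha f_\alpha$. For $y\in S$ and $a=\pi(y)$ we have
$$t^*yt-k^2E(a)=\sum_\alpha s_\alpha^*\bigl(f_\alpha yf_\alpha-f_\alpha E(a)\bigr)s_\alpha.$$
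The summands lie in the orthogonal corners determined by the $f_\alpha$. So the sum has norm at most $\|E_m(a)-E(a)\|$, which tends to zero as $m\to\infty$. Using disjoint sets of the $s_i$, we obtain any number of elements $t_j\in\mathcal N_R$ with $kt_j=0$, with $t_i^*St_j=0$ for $i\ne j$, and with $t_j^*yt_j$ arbitrarily close to $k^2E(\pi(y))$ on a prescribed finite set.

If $I$ is the ideal generated by $a$, then $\eta(a)\in M_n(B\cap I)$, and $B\cap I$ is generated by $E(I)$. By the result quoted above, $\eta$ is a point-norm limit of maps
$$a\mapsto\sum_j\sum_{\mu,\nu}c_{j\mu}^*E(a_{j\mu}^*aa_{j\nu})c_{j\nu},$$
where the sums are finite, $a_{j\mu}\in A$, and $c_{j\mu}$ is a row of length $n$ over $B$.

Fix such a map and lift each $a_{j\mu}$ to $y_{j\mu}\in S$. Then choose the $t_j$ as above, with $m$ large. The row $x=\sum_{j,\mu}y_{j\mu}t_jc_{j\mu}$ has entries in $\mathcal N_R$ and satisfies $kx=0$. Moreover $x^*yx$ is as close as we wish to $k^2\eta(\pi(y))$ on a given finite set. Including $1$ in that set bounds $\|x\|$, and the diagonal argument completes the proof. $\square$

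**4.2. Proposition.** *Let $\sigma\colon A\to M(B\otimes\mathcal K)$ be a unital ideal preserving homomorphism. Put*
$$\hat\sigma(y)=y\oplus\sigma(\pi(y))\in M(S\otimes\mathcal K),\qquad G=\hat\sigma(S)+J\otimes\mathcal K.$$
*Then there is a homomorphism $\Gamma\colon G\to\mathcal E_R$ such that $\Gamma(\hat\sigma(y))=y$ for $y\in S$, and $\Gamma(J\otimes\mathcal K)\subseteq\mathcal N_R$.*

**Proof.** Index the entries of $\sigma$ by $i,j\ge1$, so that $y$ occupies the position $(0,0)$ of $\hat\sigma(y)$. Apply (4.1) to the finite corners of $\sigma$, and use the diagonal argument to obtain an infinite sequence $x_1,x_2,\dots$ in $\mathcal N_R$. With $x_0=k$ we then have
$$x_i^*yx_j=k^2\hat\sigma(y)_{ij}\qquad\text{for }i,j\ge0,\ y\in S.$$
In particular $x_i^*x_j=\delta_{ij}k^2$. Since $k$ is a unit for $J$, the formula $\gamma(z)=\sum x_iz_{ij}x_j^*$ defines a homomorphism on finite matrices over $J$, and hence a homomorphism $\gamma\colon J\otimes\mathcal K\to\mathcal N_R$. It satisfies
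$$\gamma(z')^*y\gamma(z)=\gamma(z'^*\hat\sigma(y)z).$$
Let $d=y\gamma(z)-\gamma(\hat\sigma(y)z)$. Expanding $d^*d$ by this identity gives $d=0$.

If $\hat\sigma(y)\in J\otimes\mathcal K$, then $y\in J$ and $\gamma(\hat\sigma(y))=kyk=y$. Therefore $\Gamma(\hat\sigma(y)+z)=y+\gamma(z)$ is a well defined homomorphism. $\square$

## 5. The Main Result

The UCT enters through the following consequence of Kirchberg's classification theorem.

**5.1. Theorem** (Kirchberg, Dadarlat–Meyer, Gabe). *Let $B\subseteq A$ be a unital inclusion of separable nuclear C\*-algebras. Suppose that $I\mapsto B\cap I$ is a bijection of the ideal lattices, and that every inclusion $B\cap I\to I$ is a KK-equivalence. Then the inclusion $B\otimes\mathcal O_\infty\to A\otimes\mathcal O_\infty$ is approximately unitarily equivalent to an isomorphism.*

Indeed, both algebras are tight C\*-algebras over $X=\operatorname{Prim}(A)$. The class of the inclusion in $E$-theory over $X$ is invertible, because it is invertible over every open set [10]. For these algebras, $E$-theory and $KK$-theory over $X$ coincide [17]. Theorem G(b) of [18] gives an isomorphism with the same class, and Theorem F of [18] shows that it is asymptotically unitarily equivalent to the inclusion.

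Suppose now that $A$ is admissible, that $K_1(A)=0$, and that every ideal of $A$ satisfies the UCT. Let $B$ be as in (3.1). Projections lift from matrix algebras over $A/I$, so $K_1(I)\to K_1(A)$ is injective for every ideal $I$. Thus all ideals and corners of $A$ have trivial $K_1$. The inclusion $B\cap I\to I$ is then an isomorphism on $K$-theory, and hence a KK-equivalence. So (5.1) applies.

We remove $\mathcal O_\infty$ by means of the pair of Fock representations used in [28].

**5.2. Lemma.** *Given a finite set $F\subseteq A$, $\varepsilon>0$ and $n$, there are unital ideal preserving homomorphisms $\rho,\sigma\colon A\to M(B\otimes\mathcal K)$ and a unitary $w\in1+A\otimes\mathcal K$ such that:*

(i) *$\rho(a)-0\oplus\sigma(a)\in B\otimes\mathcal K$ for all $a\in A$;*

(ii) *$\|w\rho(a)w^*-a\oplus\sigma(a)\|<\varepsilon$ for $a\in F$;*

(iii) *$\rho$ and $\sigma$ send each $b\in B_n$ to $b\otimes1$, and $w$ commutes with $B_n\otimes1$.*

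**Proof.** Let $\alpha\colon A\otimes\mathcal O_\infty\to B\otimes\mathcal O_\infty$ be the inverse of the isomorphism in (5.1). Both of its compositions with the inclusion are approximately inner. In particular $\alpha(I\otimes\mathcal O_\infty)\subseteq I\otimes\mathcal O_\infty$ for every ideal $I$. After composing $\alpha$ with an inner automorphism of $B\otimes\mathcal O_\infty$, we may assume that it fixes $B_n\otimes1$ pointwise. Choose a unitary $u\in A\otimes\mathcal O_\infty$ with
$$\|u\alpha(a\otimes1)u^*-a\otimes1\|<\varepsilon/2\qquad\text{for }a\in F.$$
We can make $u$ almost commute with $B_n\otimes1$ as well, and so, after a small perturbation, commute with it exactly.

Let $H$ be the Hilbert space whose basis is the set of finite words in the positive integers, and let $\Omega$ be the empty word. Prefixing the letter $i$ defines isometries with orthogonal ranges, both on $H$ and on $\Omega^\perp$. We obtain unital representations $\lambda_0$ and $\lambda_1$ of $\mathcal O_\infty$ on these two spaces. The difference $\lambda_0(x)-0\oplus\lambda_1(x)$ has rank one for each generator, and hence is compact for all $x$. Writing $\lambda_i$ for $\mathrm{id}\otimes\lambda_i$, put
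$$\rho(a)=\lambda_0(\alpha(a\otimes1)),\qquad\sigma(a)=\lambda_1(\alpha(a\otimes1)),\qquad w=(1\oplus\lambda_1(u))^*\lambda_0(u).$$
Then $w\in1+A\otimes\mathcal K$, and (i) and (iii) hold. For $a\in F$, the element $w\rho(a)w^*$ is within $\varepsilon/2$ of $a\oplus\lambda_1(u^*(a\otimes1)u)$, which is within $\varepsilon/2$ of $a\oplus\sigma(a)$. $\square$

**5.3. Proposition.** *There is a homomorphism $\beta\colon A\to\mathcal E_B$ such that $\pi\circ\beta=\mathrm{id}_A$ and $\beta(b)=b$ for $b\in B$.*

**Proof.** Let $A_0$ be a countable dense $*$-subalgebra of $A$ over $\mathbb Q[i]$, containing matrix units for every $B_n$. We look for elements $\beta(a)\in B_\omega$ of norm at most $2\|a\|$, for $a\in A_0$. They must satisfy the relations of a homomorphism, fix the matrix units, and satisfy $\beta(a)-a\in\mathcal N$. By the diagonal argument, it is enough to meet finitely many of these conditions approximately. These involve a finite set $F\subseteq A_0$, and matrix units lying in a single $B_n$.

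Take $\rho$, $\sigma$ and $w$ from (5.2), with $\varepsilon$ small. By (3.2), choose a separable $S$ with $B\subseteq S\subseteq\mathcal E_B$ and $\pi(S)=A$. Let $J$, $G$ and $\Gamma$ be as in (4.2).

The algebra $A\cap B_n'$ is isomorphic to a direct sum of corners of $A$, so it has trivial $K_1$. It is also the image of $S\cap B_n'$ under $\pi$. Hence $w$ lifts to a unitary $\tilde w\in1+(S\cap B_n')\otimes\mathcal K$. Consider the homomorphism
$$\psi(a)=\tilde w\rho(a)\tilde w^*\in M(S\otimes\mathcal K).$$

Let $a\in F$ and let $y\in S$ be a lift of $a$. By (5.2.i), the element $\psi(a)-\hat\sigma(y)$ lies in $S\otimes\mathcal K$. By (5.2.ii), its image in $A\otimes\mathcal K$ has norm less than $\varepsilon$. Thus $\psi(a)$ is within $\varepsilon$ of an element
$$g(a)\in\hat\sigma(y)+J\otimes\mathcal K.$$
For $a\in B_n$ we can take $g(a)=\psi(a)=\hat\sigma(a)$, by (5.2.iii).

The element $\Gamma(g(a))$ is a lift of $a$, has norm at most $\|a\|+\varepsilon$, and equals $a$ when $a\in B_n$. Since $\psi$ and $\Gamma$ are homomorphisms, these elements satisfy the given relations up to errors which tend to zero with $\varepsilon$. $\square$

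**5.4. Theorem.** *A separable C\*-algebra $A$ is AF if and only if:*

(i) *$A$ is nuclear and every ideal of $A$ satisfies the UCT;*

(ii) *$A$ has real rank zero and stable rank one;*

(iii) *$K_0(A)$ is unperforated and $K_1(A)=0$.*

**Proof.** The conditions are well known to be necessary. Suppose that they hold. Then $A$ has an approximate unit of projections $p$, and each $pAp$ satisfies the same conditions. Indeed, its ideals are Morita equivalent to ideals of $A$, which have trivial $K_1$ as we saw above, and its $K_0$-group is an order ideal of $K_0(A)$. So we may assume that $A$ is unital, and hence admissible.

Let $B$ and $\beta$ be as above, let $F\subseteq A$ be finite and let $\varepsilon>0$. Take $\rho$, $\sigma$ and $w$ from (5.2). This time we apply (4.2) with $R=A$ and $S=C^*(A,\beta(A))$.

The map $\beta\otimes\mathrm{id}$ extends to a homomorphism $\bar\beta\colon M(A\otimes\mathcal K)\to M(S\otimes\mathcal K)$, which fixes $M(B\otimes\mathcal K)$. For $a\in F$, (5.2.ii) and its image under $\bar\beta$ read
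$$\|w\rho(a)w^*-\hat\sigma(a)\|<\varepsilon,\qquad\|\bar\beta(w)\rho(a)\bar\beta(w)^*-\hat\sigma(\beta(a))\|<\varepsilon.$$
Since $\pi\circ\beta=\mathrm{id}$, the unitary $w\bar\beta(w)^*$ belongs to $1+J\otimes\mathcal K\subseteq G$. Its image $v$ under $\Gamma$ is a unitary of $A_\omega$, and
$$\|v\beta(a)v^*-a\|<2\varepsilon\qquad\text{for }a\in F.$$

Represent $v$ by unitaries $v_m\in A$. As $\beta(a)\in B_\omega$, there is an $m$ such that every element of $F$ is at distance less than $2\varepsilon$ from $v_mBv_m^*$, and hence from $v_mB_lv_m^*$ for large $l$. Thus $A$ is AF by Bratteli's local criterion [3]. $\square$

## 6. Partial Automorphisms

We return to Exel's question. Recall from [15] that a partial automorphism of a C\*-algebra $R$ is an isomorphism $\theta\colon I\to J$ between two of its ideals. The crossed product $R\rtimes_\theta\mathbb Z$ carries a dual action of the circle, with fixed point algebra $R$. We write $\iota$ for the inclusion of $I$ in $R$.

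**6.1. Theorem.** *Let $R$ be a separable nuclear C\*-algebra whose ideals satisfy the UCT, for instance a separable commutative algebra or an AF-algebra. Let $\theta\colon I\to J$ be a partial automorphism of $R$. Then $R\rtimes_\theta\mathbb Z$ is AF if and only if:*

(i) *it has real rank zero, stable rank one and unperforated $K_0$-group;*

(ii) *the map $\theta_*-\iota_*\colon K_*(I)\to K_*(R)$ is injective on $K_0$ and surjective on $K_1$.*

**Proof.** Put $A=R\rtimes_\theta\mathbb Z$. By the generalized Pimsner–Voiculescu sequence of [15], condition (ii) says exactly that $K_1(A)=0$. So it remains to show that (5.4.i) holds whenever $A$ has real rank zero.

A crossed product by a partial automorphism is the Cuntz–Pimsner algebra of a Hilbert bimodule over the coefficient algebra. By (7.4) and (8.8) of [20], it is nuclear and satisfies the UCT when the coefficient algebra is separable and nuclear and its ideals satisfy the UCT. In particular $A$ is nuclear.

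Let $L$ be an ideal of $A$. It is generated by its projections. The circle is connected, so the dual action moves each projection to an equivalent one, and therefore leaves $L$ invariant. Hence $L$ is the closed span of its spectral subspaces. It follows that $L$ is the crossed product of $L\cap R$ by the restriction of $\theta$, and so $L$ satisfies the UCT. $\square$

By (2.6) of [16], every AF-algebra arises in this way, with $R$ commutative.
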